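\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\def\CC{\mathbb C}
\def\HH{\mathbb H}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\U{\mathcal U}
\def\Z{\mathcal Z}
\def\SL{SL(2,\mathbb C)}
\def\PSL{PSL(2,\mathbb C)}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title[The BQ-condition and cone-manifolds]{Bowditch's BQ-condition and quasifuchsian cone-manifolds}
\author{Claude}
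\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $\SL$ representation of the free group $F_2$ which has elliptic commutator and satisfies the $BQ$-condition, or equivalently is primitive stable, is the holonomy of a quasifuchsian cone-manifold. This establishes the analogue of Bowditch's conjecture for every cone angle between $0$ and $2\pi$. In general the representations concerned are not discrete.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to give a geometric meaning to Bowditch's $BQ$-condition for the representations $\rho\co F_2=\langle a,b\rangle\to\SL$ whose commutator is elliptic. Bowditch~\cite{bow} conjectured that if the commutator has trace $-2$, then the $BQ$-condition forces $\rho$ to be quasifuchsian. A computer assisted proof has recently been given by Tan, Zhang and Zhang~\cite{TZZ}. For other values of the commutator trace the condition can hold when $\rho(F_2)$ is not discrete, see~\cite{sty}. Series~\cite{series} and Lee and Xu~\cite{LX} showed that it is always equivalent to Minsky's primitive stability~\cite{minsky}. Both conditions, however, concern only primitive elements, and neither produces a hyperbolic $3$-manifold. We construct one, with a single line of cone singularities, for every elliptic value of the commutator.

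We first describe the two notions to be compared.

\subsection{The $BQ$-condition}

An element of $F_2$ is \emph{primitive} if it belongs to a free basis. We write $A=\rho(a)$ and $B=\rho(b)$.

\begin{definition}[\cite{bow,TWZ}]
An irreducible representation $\rho\co F_2\to\SL$ satisfies the \emph{$BQ$-condition} if no primitive element has trace in $[-2,2]$, and only finitely many conjugacy classes of primitive elements have trace of modulus at most $2$.
\end{definition}

Let $\ell$ denote translation length in $\HH^3$, and let $\|w\|$ be the cyclically reduced length of $w$. The $BQ$-condition implies that for some $c_0>0$,
\begin{equation}\label{growth}
\ell(\rho(w))\geq c_0\|w\|\quad\text{for all primitive } w.
\end{equation}
This follows from Fibonacci growth~\cite[Theorem 3.3]{TWZ}, or from primitive stability. It is the only consequence of the condition used in our construction.

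\subsection{Quasifuchsian cone-manifolds}

Remove a geodesic from $\HH^3$, pass to the universal cover, divide by the rotation through $\theta$, and take the metric completion. A \emph{cone-manifold of angle $\theta$} is a manifold locally modelled on the resulting space. Let $T=\RR^2/\ZZ^2$, let $p\in T$ be the origin, and identify $F_2$ with the fundamental group of $T^\circ=T\setminus\{p\}$. Let $\iota$ be the involution $z\mapsto-z$ of $T$.

\begin{definition}
A \emph{quasifuchsian cone-manifold of angle $\theta$} is a complete cone-manifold structure of angle $\theta$ on $T\times\RR$, with singular set $\{p\}\times\RR$, in which $T\times[0,1]$ has strictly convex boundary orthogonal to the singular set.
\end{definition}

The regular part has a holonomy representation $F_2\to\PSL$. For angles less than $\pi$, manifolds of this kind are the quasifuchsian manifolds with particles of Moroianu and Schlenker~\cite{MS}. Akiyoshi~\cite{aki} has studied cone structures on $T\times\RR$ by means of fundamental polyhedra.

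\subsection{The main result}

The commutator $[A,B]$ is elliptic exactly when
\begin{equation}\label{angle}
\Tr[A,B]=-2\cos(\theta/2)\quad\text{for some } 0<\theta<2\pi .
\end{equation}

\begin{introthm}\label{thmA}
Suppose that $\rho\co F_2\to\SL$ satisfies \eqref{angle} and the $BQ$-condition, or equivalently \eqref{angle} and primitive stability. Then $\rho$ is the holonomy of a quasifuchsian cone-manifold of angle $\theta$, on which $\iota\times\mathrm{id}$ acts as an isometry.
\end{introthm}

For real characters this follows from Goldman's classification~\cite{goldman}. If $\theta/\pi$ is irrational, then none of the representations in Theorem~\ref{thmA} is discrete. For $\theta=4\pi/n$, on the other hand, we obtain a criterion for discreteness. In this case, adjoining the half-turn which inverts $A$ and $B$ extends $\rho$ to a representation into $\PSL$ of
\[
\Delta_n=\langle e_1,e_2,e_3\mid e_1^2=e_2^2=e_3^2=(e_1e_2e_3)^n=1\rangle .
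\]

\begin{introthm}\label{thmB}
Let $n\geq3$ and $\Tr[A,B]=-2\cos(2\pi/n)$. Then $\rho$ satisfies the $BQ$-condition if and only if the associated representation of $\Delta_n$ is faithful and quasifuchsian.
\end{introthm}

Letting $n\to\infty$, we recover the theorem of~\cite{TZZ} without any computation (Corollary~\ref{cusp}). We do not prove the converse of Theorem~\ref{thmA} for general $\theta$, nor the analogue of Bowditch's conjecture in higher genus.

The idea of the proof is as follows. Consider all $\rho$-equivariant surfaces in $\HH^3$ of constant mean curvature $H\in(-1,1)$. Those near a strictly stable minimal surface sweep out a thin piece of cone-manifold, which we call a slab. As long as $H>0$, the top of a slab can be moved through these surfaces without destroying it, even if the motion is not monotone. Either the top becomes convex, or it arrives at another minimal surface. The minimal surfaces are the critical points of a proper function on the Teichm\"uller space of $T$. This space is a plane and the function has no local maximum, so minima outnumber saddles. It follows that some chain of slabs has convex boundary on both sides.

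Several ingredients are adapted from earlier work. The use of energy as a proper function on Teichm\"uller space follows Goldman and Wentworth~\cite{GW}. The absence of maxima is a version of Toledo's theorem~\cite{toledo}, and rests on the second variation formula of Micallef and Moore~\cite{MM}. Minimal surfaces were studied through the Gauss equation by Uhlenbeck~\cite{uhl}, and in cone-manifolds by Krasnov and Schlenker~\cite{KS}. Counting them by a degree goes back to Tomi and Tromba~\cite{TT}. The persistence of slabs is the principle that mean convex Alexandrov embeddings survive deformation, see for example~\cite{HKS}.

The paper is organised as follows. In Section~\ref{energy} we set up the variational problem, and in Section~\ref{cmc} we study its critical points. Section~\ref{slabs} is about slabs. The count is made in Section~\ref{main}, where we prove Theorems~\ref{thmA} and~\ref{thmB}.

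\section{Equivariant maps and their energy}\label{energy}

Until the end of the proof of Theorem~\ref{thmA}, we fix $\rho$ satisfying \eqref{growth} and \eqref{angle}. Then $A$ and $B$ are loxodromic without a common fixed point. Hence $\rho(F_2)$ fixes no point of $\HH^3\cup\partial\HH^3$ and preserves no geodesic.

Let $\tilde T$ be the universal cover of $T^\circ$. The deck transformations and the lifts of $\iota$ form a group $G$ containing $F_2$ with index two. The half-turn about the common perpendicular of the axes of $A$ and $B$ extends $\rho$ to a homomorphism $G\to\PSL$.

Let $\T$ be the upper half plane. Each $\tau\in\T$ identifies $T$ linearly with $\CC/(\ZZ+\tau\ZZ)$. We write $z=x+iy$ for the flat coordinate, which may be rescaled at will. Invariant quantities on $\tilde T$ are regarded as quantities on $T$, and integrals are over $T$ with respect to $dx\,dy$ unless otherwise stated.

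\subsection{The functional}

Call an $F_2$-equivariant map $f\co\tilde T\to\HH^3$ \emph{admissible} if it is locally Sobolev with $|df|\in L^r(T)$ for some $r>2$. Such a map is H\"older continuous on sectors at $p$. It therefore has a limit at each lift of $p$, and this limit lies on the axis of the corresponding conjugate of $[A,B]$. When working near $p$ we fix one lift, and refer to this geodesic as \emph{the axis}.

Choose a smooth admissible map $f_*$ which is locally constant near $p$. The bundle $f_*^*T\HH^3$ descends to $T^\circ$ and is flat near $p$. The admissible maps are the maps $\exp_{f_*}v$, where $v$ is a section of class $W^{1,r}$ for some $r>2$. Since a point has capacity zero, sections of compact support in $T^\circ$ are dense in $W^{1,2}$. This justifies the integrations by parts below.

Let $V(f)$ be the signed volume of the geodesic homotopy from $f_*$ to $f$, taken over a fundamental domain. Its first variation is $\int\langle v,f_x\times f_y\rangle$. For $|H|<1$ put
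\[
\E(\tau,f)=\tfrac12\int|f_x|^2+|f_y|^2,\qquad \F(\tau,H,f)=\E(\tau,f)-2HV(f).
\]
The Euler--Lagrange equation of $\F(\tau,H,\cdot)$ is
\begin{equation}\label{EL}
\nabla_xf_x+\nabla_yf_y+2Hf_x\times f_y=0 .
\end{equation}
Admissible solutions are smooth on $\tilde T$. As in Lawson's correspondence~\cite{lawson}, it is convenient to use the metric connection
\[
D_xv=\nabla_xv-Hf_y\times v,\qquad D_yv=\nabla_yv+Hf_x\times v .
\]
We extend $\langle\ ,\ \rangle$ and $\times$ complex bilinearly, and use $|\cdot|$ and $\|\cdot\|$ for the Hermitian pointwise and $L^2$ norms. Equation \eqref{EL} reads $D_{\bar z}f_z=0$. The curvature of $\HH^3$ is $R(X,Y)v=(X\times Y)\times v$, so for a solution
\begin{equation}\label{curv}
[D_x,D_y]v=(1-H^2)(f_x\times f_y)\times v .
\end{equation}

The second derivative of $\F$ along a geodesic homotopy with velocity $v$ is
\[
\int|\nabla v|^2+|v\times f_x|^2+|v\times f_y|^2-2H\langle v,\nabla_xv\times f_y+f_x\times\nabla_yv\rangle .
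\]
On completing the square, this becomes
\begin{equation}\label{Q}
Q(v)=\int|D_xv|^2+|D_yv|^2+(1-H^2)\bigl(|v\times f_x|^2+|v\times f_y|^2\bigr).
\end{equation}
If $Q(v)=0$ and $v\neq0$, then $v$ is parallel and $df$ takes values in the span of $v$. The image of $f$ then lies in a geodesic, which is impossible. Thus $\F(\tau,H,\cdot)$ is strictly convex. In particular an admissible solution of \eqref{EL} minimises $\F(\tau,H,\cdot)$ among admissible maps, and is unique. We denote it by $f_{\tau,H}$. By uniqueness it is $G$-equivariant.

\begin{proposition}\label{exist}
The set $\U\subset\T\times(-1,1)$ on which $f_{\tau,H}$ exists is open and contains $\T\times\{0\}$. Locally on $\U$, the map $(\tau,H)\mapsto f_{\tau,H}$ is real analytic into $W^{1,r}$ for some $r>2$.
\end{proposition}

\begin{proof}
Let $H=0$. Since $f_*$ has finite energy and $\rho$ has no fixed point at infinity, there is an equivariant harmonic map $f$ of least energy~\cite{corlette}. Let $e(t)$ be its energy on the disc of radius $t$ about $p$. One circuit of the boundary circle is mapped to an arc of length at most $C(te'(t))^{1/2}$. The ends of this arc differ by a non-trivial rotation about the axis, so the whole arc is within a comparable distance of a point of the axis. Coning to that point gives a competitor, whence $e(t)\leq Cte'(t)$. Thus $e(t)=O(t^{2\epsilon})$ for some $\epsilon>0$. As $|df|^2$ is subharmonic, $|df|=O(|z|^{\epsilon-1})$, and $f$ is admissible.

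For the other assertions, write $f=\exp_{f_*}v$ and transport the left side of \eqref{EL} back to $f_*$ along geodesics. Since $W^{1,r}\subset C^0$ and $L^{r/2}\subset W^{-1,r}$, we obtain an analytic map of $(\tau,H,v)$ with values in $W^{-1,r}$. Both inclusions are compact. Hence at a solution the linearisation in $v$ is, up to a bundle automorphism, a compact perturbation of
\[
\nabla^*\nabla+1\co W^{1,r}\to W^{-1,r}.
\]
This operator is an isomorphism for $r$ close to $2$, by Meyers' estimate~\cite{meyers}. (The proof by reverse H\"older inequalities needs only the Caccioppoli and Sobolev--Poincar\'e inequalities. These hold on discs about $p$, with parallel sections in place of constants.) The linearisation thus has index zero, and it is injective because $Q>0$. Now apply the implicit function theorem.
\end{proof}

By interior regularity, $f_{\tau,H}(z)$ is smooth in all variables away from $p$.

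\subsection{Critical points}

Define an analytic function on $\U$ by
\[
F(\tau,H)=\F(\tau,H,f_{\tau,H}).
\]
Writing $V(\tau,H)=V(f_{\tau,H})$, we have $\partial F/\partial H=-2V$. The symbols $\grad$ and $\Hess$ always refer to the variable $\tau$. Let
\[
\Z=\{(\tau,H)\in\U:\grad F=0\}.
\]
We identify a point of $\Z$ with the corresponding map. The energy of $f$ for the conformal structure with coordinate $z+\mu\bar z$ is
\begin{equation}\label{beltrami}
\frac1{1-|\mu|^2}\int2(1+|\mu|^2)|f_z|^2-4\operatorname{Re}\bigl(\mu\langle f_z,f_z\rangle\bigr).
\end{equation}
For a solution of \eqref{EL}, the function $\langle f_z,f_z\rangle$ is holomorphic and integrable on $T^\circ$. It has at most a simple pole at $p$, so it is constant. Hence $\Z$ consists exactly of the solutions which are weakly conformal.

\begin{lemma}\label{proper}
For each $R$, the set of $\tau$ for which some admissible $f$ has $\E(\tau,f)\leq R$ is relatively compact in $\T$. In particular $F(\cdot,0)$ is a proper non-negative function.
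\end{lemma}

\begin{proof}
Let $n_1,n_2$ be coprime. The closed straight lines of period $n_1+n_2\tau$ which miss $p$ represent a primitive element $w$ with $\|w\|\geq|n_1|+|n_2|$. Averaging the lengths of their images and using Cauchy--Schwarz gives
\[
c_0^2(n_1^2+n_2^2)\leq\ell(\rho(w))^2\leq2R\,|n_1+n_2\tau|^2/\operatorname{Im}\tau .
\]
The quadratic form $|n_1+n_2\tau|^2/\operatorname{Im}\tau$ has determinant one, and we have bounded its least eigenvalue below.
\end{proof}

\section{Surfaces of constant mean curvature}\label{cmc}

Where $f\in\Z$ is an immersion, let $\nu$ be the unit normal in the direction of $f_x\times f_y$, and let $e^{2u}|dz|^2$ be the induced metric, with area element $dA$. By \eqref{EL} the principal curvatures, that is, the eigenvalues of $\nabla\nu$, have the form $H\pm k$ with $k\geq0$. The Codazzi and Gauss equations say that $k=|q|e^{-2u}$ with $q$ holomorphic, and that
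\begin{equation}\label{gauss}
u_{xx}+u_{yy}=\lambda,\qquad\text{where}\quad\lambda=(1-H^2)e^{2u}+|q|^2e^{-2u}.
\end{equation}

\subsection{The induced metric}

Scale the flat metric so that the shortest period is $1$. Put $d(z)=\min\{1,2\dist(z,p)\}$ and $\beta=2\pi-\theta$.

\begin{proposition}\label{metric}
Each $f\in\Z$ is an immersion of $\tilde T$, with $q$ constant and $\int\lambda=\beta$. There are a constant $C$, depending only on $\rho$, and a $C$-Lipschitz function $u_0$ on $T$, such that
\begin{equation}\label{est}
\Bigl|u+\frac{\beta}{2\pi}\log d-u_0\Bigr|\leq C,\qquad|q|\leq Ce^{u_0},\qquad C^{-1}\leq e^{2u_0}\leq C\Area(f).
\end{equation}
In particular $k=O(d^{\beta/\pi})$, uniformly on $\Z$.
\end{proposition}

\begin{proof}
Since $D_{\bar z}f_z=0$, the zeros of $f_z$ are isolated and of finite order. By \eqref{gauss}, $u$ is subharmonic on $T^\circ$, and each zero contributes an atom of mass at least $2\pi$ to its Laplacian. As $e^{ru}$ is integrable for some $r>2$, the mean value inequality gives $u\leq-(2/r)\log|z|+O(1)$ near $p$. Hence $u+(2/r)\log|z|$ extends subharmonically across $p$. The Laplacian of $u$ on $T$ is therefore a finite measure, whose atom at $p$ is $-\beta'$ for some $\beta'\leq4\pi/r<2\pi$. Its total mass is zero. It follows that $f_z$ has no zeros and that $\int\lambda=\beta'>0$.

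Integrability of $\lambda$ shows that $|q|^2|z|^{4/r}$ is integrable near $p$. So $q$ has at most a simple pole, and is constant.

Next we prove \eqref{est} with $\beta'$ in place of $\beta$, allowing the constants to depend on $\beta'$. The argument is in the style of Brezis and Merle~\cite{BM}. The Green's function of $T$ differs from $(\log d)/2\pi$ by a Lipschitz function, uniformly over all flat tori of shortest period $1$. Hence
\[
u=U-\frac{\beta'}{2\pi}\log d+u_0,\qquad U=\frac1{2\pi}(\log d)*\lambda\leq0,
\]
with $u_0$ uniformly Lipschitz. Fix $1<s<2\pi/\beta'$. By Jensen's inequality,
\[
e^{-2sU}\leq d^{-s\beta'/\pi}*(\lambda/\beta').
\]
Thus $e^{-2U}$ is uniformly bounded in $L^s(\Omega)$ for every disc $\Omega$ of radius $1/2$. By Cauchy--Schwarz, $\int_\Omega e^{2U}$ is bounded below. Using $U\leq0$ and $\int_\Omega\lambda\leq\beta'$, we find
\[
(1-H^2)e^{2u_0}+|q|^2e^{-2u_0}\leq C .
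\]
It follows that $\lambda\leq C(d^{-\beta'/\pi}+e^{-2U})$ is bounded in $L^s(\Omega)$, and H\"older's inequality gives $U\geq-C$. This proves the first two estimates, and also $e^{2u_0}\leq C\Area(f)$. The closed straight line of flat length $1$ through almost any point $z$ represents a primitive element. Its image has length at most $Ce^{u_0(z)}$, since $\beta'<2\pi$. So $u_0$ is bounded below by \eqref{growth}.

It remains to see that $\beta'=\beta$. The frame $(e^{-u}f_x,e^{-u}f_y,\nu)$ defines an equivariant map $\tilde T\to\PSL$. Its Maurer--Cartan form descends to a flat $\SL$ connection on $T^\circ$, whose holonomy is conjugate to $\rho$ up to the signs of $A$ and $B$. This form is the sum of an infinitesimal rotation about $\nu$ through the angle $\pm(u_x\,dy-u_y\,dx)$ and terms of size $O(e^u|dz|)$. Round a small circle about $p$, the rotation angle integrates to $\pm\beta'+o(1)$, while the norms of the other terms integrate to $o(1)$. Therefore $\Tr[A,B]=2\cos(\beta'/2)$. Comparison with \eqref{angle} gives $\beta'=2\pi-\theta$.
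\end{proof}

\begin{corollary}\label{compact}
The function $H\co\Z\to(-1,1)$ is proper.
\end{corollary}

\begin{proof}
We have $(1-H^2)\Area(f)\leq\beta$. Along a sequence in $\Z$ with $|H|\leq h<1$, the energy, which equals the area, is therefore bounded. By Lemma~\ref{proper}, $\tau$ stays in a compact set. By \eqref{est}, $|df|\leq Cd^{-\beta/2\pi}$. In particular $A$ and $B$ displace the image of a base point by bounded amounts. Since $\rho$ has no fixed point at infinity, this image stays in a compact set. A subsequence converges smoothly on $\tilde T$ to a conformal solution with the same gradient bound, and this solution is admissible.
\end{proof}

\subsection{Stability}

The next result is the reason why the method works for the torus.

\begin{proposition}\label{trace}
At every point of $\Z$, the trace of $\Hess F$ is positive.
\end{proposition}

\begin{proof}
Use $\mu$ as a local coordinate on $\T$. Since $\langle f_z,f_z\times v\rangle=0$, it follows from \eqref{Q} and \eqref{beltrami} that the second derivative of $\F$ in the direction $(\mu,v)$ is
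\begin{equation}\label{S}
S(\mu,v)=8|\mu|^2\|f_z\|^2-16\operatorname{Re}\Bigl(\mu\int\langle f_z,D_zv\rangle\Bigr)+Q(v).
\end{equation}
Let $v_1,v_2$ be the derivatives of $f_{\tau,H}$ in the directions $\mu=1$ and $\mu=i$, and put $W=v_1+iv_2$. The trace is $S(1,v_1)+S(i,v_2)$.

By \eqref{curv} and integration by parts, the cross term in $\|D_xW-iD_yW\|^2$ is
\[
i(1-H^2)\int\langle(f_x\times f_y)\times W,\bar W\rangle .
\]
This is minus the cross term in $(1-H^2)\|W\times f_x+iW\times f_y\|^2$. Hence
\[
Q(v_1)+Q(v_2)=4\|D_zW\|^2+4(1-H^2)\|W\times f_{\bar z}\|^2,
\]
and the trace equals
\[
4\|D_zW-2f_{\bar z}\|^2+4(1-H^2)\|W\times f_{\bar z}\|^2 .
\]
If this vanishes, then $W=\sigma f_{\bar z}$ for a function $\sigma$ on $T^\circ$, and $\sigma_z=2$ because $D_zf_{\bar z}=0$. But $\sigma$ is bounded by \eqref{est}, so Stokes' theorem gives $\int\sigma_z=0$, a contradiction.
\end{proof}

Let $\Delta$ be the Laplacian of the induced metric, and let
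\[
L=-\Delta+2(1-H^2-k^2)
\]
be the Jacobi operator. Under a variation with normal velocity $\phi$, the derivative of the mean curvature is $L\phi/2$. Call $f\in\Z$ \emph{stable} if
\[
J(\psi)=\int\bigl(|\nabla\psi|^2+2(1-H^2-k^2)\psi^2\bigr)\,dA\geq0
\]
for all $\psi\in C_c^\infty(T^\circ)$. By density and \eqref{est}, the inequality then holds on $W^{1,2}(T)$.

\begin{lemma}\label{stable}
A point of $\Z$ is stable if and only if $\Hess F\geq0$ there. Every unstable point has $\det\Hess F<0$.
\end{lemma}

\begin{proof}
Along a variation of compact support in $T^\circ$, with normal velocity $\psi$, the second derivative of $\Area-2HV$ is $J(\psi)$.

Suppose that $\Hess F\geq0$, and let $f_s=\exp_f(s\psi\nu)$. The conformal structure induced by $f_s$ defines a smooth path $\tau(s)$ in $\T$. After conformal reparametrisation $f_s$ is admissible, and its energy equals its area. Thus $\Area(f_s)-2HV(f_s)\geq F(\tau(s),H)$, with equality at $s=0$. Hence $J(\psi)\geq0$.

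Conversely, if $\Hess F$ has a negative direction, then $S(\mu,v)<0$ for some $\mu$ and $v$. By density we may take $v$ smooth and of compact support. Since area is at most energy, $J(\langle v,\nu\rangle)<0$. The last assertion now follows from Proposition~\ref{trace}.
\end{proof}

\begin{lemma}\label{convex}
If $f\in\Z$ is stable and $|H|$ is sufficiently close to $1$, then $k<1/2$ everywhere. In particular both principal curvatures have the sign of $H$.
\end{lemma}

\begin{proof}
Suppose that $k(z_0)\geq1/2$. By \eqref{est}, $u_0(z_0)$ is bounded and $|q|$ is bounded below, by constants depending only on $\rho$. Hence the integral of $k^2\,dA$ over the flat disc of radius $1/2$ about $z_0$ is at least a fixed $c>0$. For $R\geq1$, put $\psi=\max\{0,1-\dist(\cdot,z_0)/R\}$. The support of $\psi$ has flat area at most $2R$. Since $u_0$ is Lipschitz, it has induced area at most some $C(R)$. Therefore
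\[
J(\psi)\leq2/R+2(1-H^2)C(R)-c/2 .
\]
This is negative if we choose first $R$ large and then $|H|$ close to $1$.
\end{proof}

\section{Slabs}\label{slabs}

We need a class of maps slightly larger than $\Z$. By a \emph{surface} we mean a $G$-equivariant smooth immersion $g\co\tilde T\to\HH^3$ which near $p$ agrees with a member of $\Z$ followed by a translation along the axis. A \emph{family} of surfaces is required to vary continuously in $C^\infty_{\rm loc}$, and to have this form on a fixed disc about $p$, with the member of $\Z$ and the translation varying continuously. The \emph{minimal surfaces} are the members of $\Z$ with $H=0$.

\begin{lemma}\label{collar}
Let $g$ be a surface. For small $t_0>0$, the map $(z,t)\mapsto\exp_{g(z)}(t\nu)$ is the developing map of a cone-manifold structure of angle $\theta$ on $T\times(-t_0,t_0)$, singular along $\{p\}\times(-t_0,t_0)$. We call this the \emph{collar} of $g$. In a compact family $t_0$ can be chosen uniformly, and sufficiently close members are graphs of uniformly small functions in each other's collars.
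\end{lemma}

\begin{proof}
Only a neighbourhood of $p$ needs comment. Let $\xi$ be the distance from $z$ to $p$ in the induced metric. By Proposition~\ref{metric}, $\xi\to0$ as $z\to p$, and the principal curvatures are bounded. So $\nu$ has a limit at $p$, from which it differs by $O(\xi)$. This limit is fixed by the commutator, and so points along the axis.

A shortest path on the surface from $z$ to $p$ has bounded curvature in $\HH^3$ and ends orthogonally to the axis. Hence $g(z)$ is at distance $\xi+O(\xi^2)$ from the axis, and $\exp_{g(z)}(t\nu)$ is at distance comparable to $\xi$ when $|t|$ is small. Near $p$, the projection of the surface to a plane perpendicular to the axis is therefore a local homeomorphism which approaches the axis exactly when $z\to p$. It identifies a neighbourhood of $p$ with a neighbourhood of the vertex of a cone. The angle of this cone is the limiting total turning of the image of a small circle, which is $2\pi-\beta=\theta$. The same applies to the parallel surfaces, proving the first assertion.

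These estimates are uniform in a compact family. A nearby surface therefore lifts to the collar of $g$, is transverse to the lines $z=\mathrm{const}$, and meets the singular line only at $p$. Its projection to $T^\circ$ is a covering close to the identity, and hence a homeomorphism.
\end{proof}

\begin{definition}
A \emph{slab} from a surface $f$ to a surface $g$ is a cone-manifold structure with boundary on $T\times[0,1]$, of angle $\theta$ along $\{p\}\times[0,1]$, with a $G$-equivariant developing map. We require this map to restrict to $f$ on the bottom and to $g$ on the top, up to $G$-equivariant reparametrisation. The normal $\nu$ must point inwards on the bottom and outwards on the top. If a slab exists, we write $f\prec g$.
\end{definition}

The developing map need not be injective. Note that $\iota\times\mathrm{id}$ is an isometry of a slab, which rotates through $\theta/2$ about the singular line. Slabs can be stacked, since near a common boundary they form the two halves of a collar. Thus $\prec$ is transitive.

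\begin{lemma}\label{thin}
Let $g_s$ be a family of surfaces which is $C^1$ in $s$ for the uniform topology. Suppose that its normal velocity at $s=0$ is positive on all of $T$. Then $g_{-s}\prec g_0\prec g_s$ for all small $s>0$.
\end{lemma}

\begin{proof}
Lift $g_s$ to the collar of $g_0$. The gradient of the collar coordinate $t$ is uniformly continuous, and equals $\nu$ along $g_0$. So the derivative of $t(g_s(z))$ in $s$ is positive for all $z$ and all small $s$. The region between $g_0$ and the graph $g_s$ is the required slab.
\end{proof}

The remaining two results of this section also hold, with the same proofs, if we reverse $\prec$ and the sign of the mean curvature.

\begin{proposition}\label{continue}
Let $m$ be a minimal surface, and let $g_s$, $s\in[0,1]$, be a family of surfaces of positive mean curvature. If $m\prec g_0$, then $m\prec g_1$.
\end{proposition}

\begin{proof}
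We claim that there is $\epsilon>0$ such that, in any slab from $m$ to any $g_s$, the half collar $T\times(-\epsilon,0]$ of the top is embedded and disjoint from the bottom. Granted this, attach the outer half collar and cut along the graph $g_{s'}$ given by Lemma~\ref{collar}. This produces a slab from $m$ to $g_{s'}$ whenever $|s-s'|$ is less than a fixed constant, and the proposition follows.

Let $e\leq t_0$ be the largest depth to which the open half collar embeds disjointly from the bottom, and suppose that $e<t_0$. Its image is the open $e$-neighbourhood of the top, and the embedding extends continuously to the parallel surface $P=T\times\{-e\}$. The mean curvature of $P$ with respect to $\nu$ differs from that of $g_s$ by $O(e)$. So it is enough to obtain a contradiction from the assumption that $P$ has positive mean curvature.

First, $P$ does not meet the bottom. At a regular point it would touch $m$ from above, and so have mean curvature at most $0$ there. At the singular point, the normal segment from the top is a shortest path to the bottom, so it runs along the singular line. Both $P$ and $m$ are then orthogonal to this line, and they are umbilic there by Proposition~\ref{metric}. Comparing their heights to second order along a radial curve gives the same contradiction.

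Next, suppose that two distinct normal segments of length $e$, starting at $z$ and $z'$, end at the same interior point. Then they meet at angle $\pi$. For otherwise a short chord across the angle would lie in the open $e$-neighbourhood of the top. It would join $(z,-e+\eta)$ to $(z',-e+\eta)$ inside the collar, with length tending to $0$ with $\eta$, which is impossible.

It follows that $(z,-e)$ is not on the singular line if $z\neq p$. Indeed, if $\iota z=z$, then the normal segment lies in a different component of the fixed set of $\iota\times\mathrm{id}$. If $\iota z\neq z$, then the segments from $z$ and $\iota z$ would meet at an angle at most $\theta/2<\pi$.

Finally, $P$ does not meet itself at a regular point. The two sheets would touch with opposite normals, without crossing, each normal pointing away from the other sheet. The sum of their mean curvatures would then be at most $0$.

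Thus the closed half collar is embedded, misses the bottom, and meets the singular line only over $p$. It can therefore be extended, contrary to the choice of $e$.
\end{proof}

Let $m'$ be an unstable minimal surface. By Lemma~\ref{stable} it is a non-degenerate critical point, so near $m'$ the set $\Z$ is an analytic arc $g_H$ parametrised by $H$. The surfaces $g_H$ may cross $m'$. Nevertheless, we can pass to the limit $H=0$.

\begin{proposition}\label{saddle}
In this situation, let $m$ be a minimal surface such that $m\prec g_H$ for all small $H>0$. Then $m\prec m'$.
\end{proposition}

\begin{proof}
We push $g_H$ below $m'$ while keeping its mean curvature positive. Let $L$ be the Jacobi operator of $m'$. Let $Y$ be the Killing field of translation along the axis in the direction of $\nu(p)$. On a small round disc $\Omega$ about $p$, the function $\kappa=\langle Y,\nu\rangle$ is positive and $\iota$-invariant, and $L\kappa=0$.

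Since $m'$ is unstable, there is a smaller concentric disc $\Omega'$ such that the first Dirichlet eigenvalue of $L$ on $T\setminus\Omega'$ is negative. Let $\omega$ be the positive eigenfunction, extended by zero. It is $\iota$-invariant. Choose $\epsilon>0$ so that $\omega>2\epsilon\kappa$ on $\partial\Omega$. Take a smooth convex function $h$ with $h(t)=1$ for $t\leq1/2$ and $h(t)=t$ for $t\geq3/2$. Set $\chi=\epsilon\kappa\,h(\omega/\epsilon\kappa)$ on $\Omega$, and $\chi=\omega$ elsewhere. Then $\chi$ is positive on $T$, smooth on $T^\circ$, and equal to $\epsilon\kappa$ near $p$. Moreover $L\chi\leq0$, because on $\Omega$ we have
\[
L\chi=h'L\omega-\epsilon\kappa\,h''\,|\nabla(\omega/\epsilon\kappa)|^2 .
\]

By a partition of unity, choose Killing fields $X(z)$ of $\HH^3$, depending smoothly and $G$-equivariantly on $z\in\tilde T$, such that $X(z)=\epsilon Y$ near $p$, and such that the normal component of $X(z)$ at $m'(z)$ is $\chi(z)$. For small $H$ and $t$, define a surface by
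\[
g_{H,t}(z)=\exp(-tX(z))\,g_H(z).
\]
Its mean curvature is $H$ near $p$. On the remaining compact set it is
\[
H-\tfrac12tL\chi+O(H^2+t^2).
\]
Let $\phi$ be the normal velocity of $g_H$ at $H=0$, and fix $M>0$ with $\phi-M\chi<0$ on $T$. For small $H>0$, the surfaces $g_{H,t}$ with $0\leq t\leq MH$ have positive mean curvature. So $m\prec g_{H,MH}$ by Proposition~\ref{continue}. On the other hand, $g_{H,MH}\prec m'$ by Lemma~\ref{thin}.
\end{proof}

\section{The Bowditch condition implies quasifuchsian}\label{main}

We begin by describing $\Z$ near $H=0$. No genericity assumption on $\rho$ is needed.

\begin{lemma}\label{arc}
Near a minimal surface $m$, the set $\Z$ is a regular analytic arc $g_s=(\tau(s),H(s))$ with $g_0=m$. If $m$ is stable, the arc can be oriented so that its normal velocity at $m$ is positive on $T$. With this orientation, $\det\Hess F$ has the same sign as $H'(s)$ for all small $s$.
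\end{lemma}

\begin{proof}
We have already dealt with the unstable case, so let $m$ be stable. The differential of $\grad F$ is
\begin{equation}\label{diff}
(\dot\tau,\dot H)\mapsto(\Hess F)\dot\tau-2\dot H\grad V .
\end{equation}
Take a non-zero vector in its kernel. Let $v$ be the corresponding derivative of $f_{\tau,H}$, and put $\phi=\langle v,\nu\rangle\in W^{1,r}(T)$. The variation is conformal to first order, so $L\phi=2\dot H$. This holds on $T^\circ$, and hence weakly on $T$.

We check that $\phi\not\equiv0$. Otherwise $\dot H=0$ and $v=\sigma m_{\bar z}+\bar\sigma m_z$, with $\sigma$ bounded. If $\mu$ corresponds to $\dot\tau$, then conformality to first order says that $\sigma_z=\bar\mu$. Integrating gives $\mu=0$, a contradiction.

If $\dot H>0$, then $\phi^-=\max\{-\phi,0\}$ satisfies $J(\phi^-)=-2\dot H\int\phi^-dA$, so $\phi\geq0$ by stability. If $\dot H=0$, then $|\phi|$ minimises $J$, so $L|\phi|=0$. In the flat coordinate, the potential of $L$ is integrable to a power greater than $1$. The weak Harnack inequality therefore applies on all of $T$, including at $p$. It gives $\phi>0$ in the first case, and $\phi>0$ or $\phi<0$ in the second.

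If $\Hess F$ is non-degenerate at $m$, it is positive definite, and we take $s=H$. Otherwise, by Proposition~\ref{trace}, its kernel is spanned by one vector $\dot\tau$, which we choose so that $\phi>0$. Then
\[
\langle\grad V,\dot\tau\rangle=\int\phi\,dA>0 .
\]
So \eqref{diff} is surjective, and $\Z$ is an analytic arc with tangent $(\dot\tau,0)$. Let $\alpha(s)$ be the smaller eigenvalue of $\Hess F$ along the arc, with eigenvector $\zeta(s)$ tending to $\dot\tau$. The other eigenvalue is positive. Since the tangent to the arc is in the kernel of \eqref{diff},
\[
\alpha(s)\langle\zeta(s),\tau'(s)\rangle=2H'(s)\langle\zeta(s),\grad V\rangle .
\]
Both inner products are positive for small $s$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{finite}
There are finitely many minimal surfaces. The sum of their indices, as zeros of the vector field $\grad F(\cdot,0)$, is $1$.
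\end{lemma}

\begin{proof}
By Corollary~\ref{compact}, Lemma~\ref{arc} and analyticity, the non-isolated critical points of $F(\cdot,0)$ form a closed $1$-manifold. Suppose that it contains a circle. Then $F(\cdot,0)$ is constant on the circle, and by Proposition~\ref{trace} it is larger just inside. So it has a local maximum inside the circle, contrary to the same proposition. The sum of the indices is the Euler characteristic of $\T$, because $F(\cdot,0)$ is proper and bounded below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Each minimal surface $m$ divides its arc into two \emph{branches}, $s>0$ and $s<0$. By Lemmas~\ref{arc} and~\ref{finite} and analyticity, we may shorten the arcs so that $H$, $H'$ and $\det\Hess F$ do not vanish on any branch. The \emph{sign} of a branch is the sign of $\det\Hess F$ on it. Say that a branch is \emph{rising} if its sign agrees with that of $H$, and \emph{falling} otherwise.

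By invariance of degree, the index of $m$ is the sum of the signs of its branches in $\{H>0\}$, and also the sum of the signs of its branches in $\{H<0\}$. So its two branches either lie on opposite sides and have equal signs, or lie on the same side and have opposite signs. In both cases, $m$ has one rising and one falling branch. By Lemma~\ref{finite}, the sum of the signs of all branches is $2$.

The set $\Z$ is real analytic, and so locally path connected. Let $\mathcal C$ be a component of $\Z\cap\{H>0\}$. By Corollary~\ref{compact}, the degree of $\grad F(\cdot,h)$ around the compact set $\mathcal C\cap\{H=h\}$ is independent of $h\in(0,1)$. Call it $n(\mathcal C)$. Letting $h\to0$, we see that $n(\mathcal C)$ is the sum of the signs of the branches in $\mathcal C$. Unstable points have degree $-1$ by Lemma~\ref{stable}. Hence:
\begin{equation}\label{reach}
\text{if $n(\mathcal C)>0$, then $\mathcal C$ has a stable point at every level $h\in(0,1)$.}
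\end{equation}

Suppose that $\mathcal C$ contains a positive branch at $m$. Then $m$ is stable by Lemma~\ref{stable}. By Lemma~\ref{arc} we have $H'>0$ on this branch, so it is the branch $s>0$. Lemma~\ref{thin} and Proposition~\ref{continue} now give
\begin{equation}\label{above}
m\prec g\quad\text{for every } g\in\mathcal C .
\end{equation}
If $\mathcal C$ also contains a negative branch at $m'$, then $m\prec m'$. For unstable $m'$ this is Proposition~\ref{saddle}. For stable $m'$, the negative branch is the branch $s<0$ by Lemma~\ref{arc}, so $m\prec g_s\prec m'$ by Lemma~\ref{thin}. The corresponding statements hold for the components of $\Z\cap\{H<0\}$, with $\prec$ reversed.

In each component, on either side, pair positive with negative branches until those left over all have the same sign. Every pair consists of the rising branch of some $m$ and the falling branch of some $m'$, and we have just shown that then $m\prec m'$. Draw an edge from $m$ to $m'$ for each pair. Every vertex has at most one outgoing and one incoming edge. The resulting finite graph is thus a disjoint union of directed cycles and directed paths, where a path may be a single vertex.

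Each path has exactly two unpaired branches, namely the falling branch at its start and the rising branch at its end. The signs of paired branches cancel, and the sum of all signs is $2$. So there is a path
\[
m_0\prec m_1\prec\dots\prec m_j,\qquad j\geq0,
\]
both of whose unpaired branches are positive.

The rising branch at $m_j$ then lies in a component $\mathcal C$ of $\Z\cap\{H>0\}$ with $n(\mathcal C)>0$. By \eqref{reach}, \eqref{above} and Lemma~\ref{convex}, there is a surface $g^+$ with positive principal curvatures such that $m_j\prec g^+$. In the same way, the falling branch at $m_0$ gives a surface $g^-\prec m_0$ with negative principal curvatures. Stacking, we obtain a slab from $g^-$ to $g^+$, whose boundary is strictly convex and orthogonal to the singular line.

By convexity, the outward normal flow from each boundary component is an immersion for all time, and the parallel surfaces have bounded curvature. As in Lemma~\ref{collar}, it defines a cone-manifold structure on $T\times[0,\infty)$. Attach these two ends to the slab. The flow time is the distance from the slab, so the result is complete. It is a quasifuchsian cone-manifold of angle $\theta$, and its developing map is $G$-equivariant.
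\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Suppose that $\rho$ satisfies the $BQ$-condition, and apply Theorem~\ref{thmA} with $\theta=4\pi/n$. The quotient by $\iota\times\mathrm{id}$ has four singular lines, with angles $\pi,\pi,\pi,2\pi/n$. It is a complete hyperbolic orbifold with fundamental group $\Delta_n$ and compact convex core. So its holonomy is faithful and quasifuchsian.

Conversely, a faithful quasifuchsian representation of $\Delta_n$ is quasiconformally conjugate to a Fuchsian one, and translation lengths in the two are comparable. The Fuchsian one restricts on $F_2$ to the holonomy of a hyperbolic torus with one cone point, which satisfies the $BQ$-condition~\cite{goldman,TWZ}. Hence $\rho$ satisfies \eqref{growth}, which implies the $BQ$-condition.
\end{proof}

\begin{corollary}[Bowditch's conjecture, see \cite{TZZ}]\label{cusp}
If $\Tr[A,B]=-2$ and $\rho$ satisfies the $BQ$-condition, then $\rho$ is quasifuchsian.
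\end{corollary}

\begin{proof}
The $BQ$-condition is open in the character variety~\cite[Theorem 3.2]{TWZ}, and the commutator trace is an open map. So $\rho$ is a limit of representations $\rho_n$ which satisfy the $BQ$-condition and have commutator trace $-2\cos(2\pi/n)$. These are discrete by Theorem~\ref{thmB}. By~\cite{JK}, $\rho$ is discrete, and $\ker\rho\subset\ker\rho_n$ for large $n$, where we work in $\PSL$.

Every non-trivial element of $F_2$ survives in $\Delta_n$ for large $n$, since Fuchsian cone tori can be chosen to converge to a punctured torus. So $\rho$ is faithful. The same applies to all nearby representations with commutator trace $-2$, and therefore $\rho$ is quasifuchsian by Sullivan's theorem~\cite{sullivan}.
\end{proof}

The count in the proof of Theorem~\ref{thmA} depends on the fact that a critical point of degree $+1$ is stable. In higher genus the energy may have critical points of Morse index two, and the argument as it stands does not apply.

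\end{document}
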